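\documentclass[11pt]{article}
\usepackage[textwidth=6in,textheight=8.6in,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\cod}{cod}
\DeclareMathOperator{\tr}{tr}

\begin{document}

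\title{\textbf{JUMPING PAST THE RECOLLISION TIME\\ IN THE RANDOM LORENTZ GAS}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
A particle moving with unit mean free path among random balls of small radius $r$ in $\R^d$ is described, for bounded times, by a Markov jump process. The diffusion coefficient of that process was known to govern the mechanical motion only before the time $r^{-(d-1)}$ at which recollisions of every complexity set in. We show that it remains valid beyond this time. For Poisson discs in the plane, and for a hard-core gas in every dimension, we prove the invariance principle with this coefficient on all time scales up to $\exp(r^{-\gamma})$. For Poisson balls in three dimensions we reach $r^{-10/3+\varepsilon}$, where the previous range was $o(r^{-2}|\log r|^{-2})$. The proof embeds an exact reversible jump process in the deterministic trajectory and compares it with its average over the environment.
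\end{abstract}

\tableofcontents

\section{Introduction}
The Lorentz gas consists of a point particle that is reflected elastically by fixed, randomly placed balls. It was proposed in \cite{Lorentz} as a model for electrons in a metal, and it is the simplest mechanical system for which kinetic theory predicts a transport coefficient. If successive collisions are treated as independent, the particle diffuses, and in three dimensions its diffusion coefficient is one third of the speed times the mean free path. In the mechanical system the collisions are not independent, since the particle returns to balls that it has met and to regions that it has found empty. The question is for how long the prediction survives this memory.

Let the balls have radius $r\to0$ and let the mean free path be one. For bounded times, convergence to a Markovian random flight is due to Gallavotti \cite{Gallavotti} and Spohn \cite{Spohn}, and in a fixed typical environment to Boldrighini, Bunimovich and Sinai \cite{BBS}. Diffusive limits with slowly diverging parameters were obtained in the plane in \cite{BNPP}. To our knowledge, the longest time scale on which the kinetic diffusion coefficient has been established is that of Lutsko and T\'oth \cite{LT}. They prove the invariance principle for Poisson balls in $d=3$ up to times $o(r^{-2}|\log r|^{-2})$, and indicate the range $o(r^{-1}|\log r|^{-1})$ for $d=2$. Their method keeps the mechanical path close to a random flight. They explain that it cannot pass the time $r^{-(d-1)}$, after which recollision patterns of all kinds occur, and that longer times call for a different idea. We refer to \cite{AL,DL} for related questions from the viewpoint of hyperbolic dynamics.

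Our question is an analogue of one from the theory of metastable systems. Dolgopyat and Wright \cite{DW} approximate the diffusion coefficient of an expanding map with nearly invariant intervals by that of a jump process between the intervals. Gonz\'alez-Tokman and Peters \cite{GTP} do this in a random environment. They compare the jumps of the system with an \emph{averaged} jump process over bounded times, and then use a separate tail estimate to carry the comparison over to the diffusion coefficient. Our argument has a similar outline, with scatterers in place of intervals and with the bundles of flights between scatterers in place of holes. The state space is now infinite, so there is no spectral gap from which to get the tail estimate. We obtain it from reversibility instead. Recollisions are never excluded: they are absorbed into the jump rates.

Several ideas are borrowed. Writing a weight of infinite range as a mixture of weights of finite range, in order to produce regeneration times, goes back to \cite{Lalley,Kalikow}; see also \cite{CFF}. The itinerary of a Lorentz particle is viewed as a reversible process with memory in \cite{AL}. We use shortest broken lines as in \cite{BFK}, a nonlinear version of the monotone quadratic form of billiard theory \cite{Wojtkowski}, and Hill's determinant formula \cite{BT}. The coupling in Lemma~\ref{lem:coupling} is a variant of the one in \cite{LT}. The treatment of the reversible chain follows \cite{KV,DFGW,LZ}.

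\subsection{Statement of main results}
Fix $d\geq2$ and $A\geq0$. For $r>0$ let $\eta$ be a Poisson process in $\R^d$ of intensity $\rho=1/(v_{d-1}r^{d-1})$, where $v_{d-1}$ is the volume of the unit ball of $\R^{d-1}$. Let
$$\omega=\{b\in\eta \mid \text{no other point of $\eta$ lies within distance $Ar$ of $b$}\}.$$
The scatterers are the balls of radius $r$ centred at the points of $\omega$. For $A=0$ this is the Poisson Lorentz gas. For $A\geq2$ the balls are disjoint and $\omega$ is Mat\'ern's hard-core process. We condition on the origin being uncovered, which has probability $1-O(r)$, and launch the particle from there with unit speed in a uniformly random direction. We write $X(t)$ for its position and $\bP$ for the joint law of $\eta$ and $X$.

A \emph{pointed trajectory} is a bi-infinite trajectory with one distinguished collision. Given $\eta$, let $\mu$ be the Liouville measure on pointed trajectories, normalised so that a fully exposed ball carries mass $1/\rho$. Let $\nu$ be obtained by restricting $\mu$ to collisions with balls centred in $[0,1)^d$ and averaging over $\eta$. We write $\nu(f;B)=\int_Bf\,d\nu$. Trajectories will carry auxiliary random marks, and we use the same letters for the measures extended to the marks.

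Our first result finds an exact Markov chain inside the mechanical motion. The quantity $\cod(b,b')$, defined in Definition~\ref{def:passage}, counts scatterers that are in clear view of both $b$ and $b'$.

\begin{theorem}\label{thm:chain}
For $r$ sufficiently small there is a randomised rule which selects certain collisions, called \emph{regenerations}, and which commutes with translations, time shifts and time reversal. It has the following properties. Let $R_b$ be the set of trajectories pointed at a regeneration on the ball $b$, let $\pi(b)=\mu(R_b)$, and let $c(b,b')$ be the measure of those whose next regeneration is on $b'$. Then for almost every $\eta$:
\begin{itemize}
\item[(a)] $c(b,b')=c(b',b)$ and $\sum_{b'}c(b,b')=\pi(b)\leq1/\rho$.
\item[(b)] Call the sequence of centres hit from one regeneration to the next an \emph{excursion}. If $\pi(b)>0$, then under $P_b=\mu(\,\cdot\mid R_b)$ the past and future excursions are independent. Given the first $n$ future excursions, the last of which ends at $b'$, the later ones have law $P_{b'}$.
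\item[(c)] There is $c_*=c_*(d)>0$ such that $c(b,b')\geq(c_*/\rho)^2\cod(b,b')\sqrt{\pi(b)\pi(b')}$.
\end{itemize}
\end{theorem}

The second result compares the jumps of this chain with their average over $\eta$ and controls the long ones. Put $R=\bigcup_bR_b$, and on $R$ let $\diam$ denote the diameter of the first excursion. Set
$$\kappa=\frac{\min(2,d-1)}{d}.$$
Condition \textbf{(S)}, stated in Section~\ref{sec:long}, says that small groups of scatterers able to trap the particle are sparse. In Section~\ref{sec:examples} we show that \textbf{(S)} holds if $d=2$ (for every $A\geq0$), and if $A>1+d/2$ (for every $d$).

\begin{theorem}\label{thm:jumps}
In the setting of Theorem~\ref{thm:chain}, the following hold as $r\to0$.
\begin{itemize}
\item[(a)] Uniformly over translation invariant functions $f$ of the first excursion with $|f|\leq1$,
$$\E\Big|\rho\int_{R_0}f\,d\mu-\nu(f;R)\Big|\to0,$$
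where the integral over $R_0$ is computed in the configuration $\eta\cup\{0\}$.
\item[(b)] For all $t\geq0$, $\ \bP(\text{no regeneration in }[0,t])\leq Ce^{-ct}+\sqrt r$.
\item[(c)] Let $\gamma>0$ be sufficiently small, $K=\lceil r^{-\gamma}\rceil$ and $L=K^5$. There is $\cN\subset R$ with $\nu(\cN)\leq e^{-cK}$ such that
\begin{equation}\label{eq:long}
\nu\big(\diam\,;\,(R\setminus\cN)\cap\{\diam>L\}\big)\leq K^{C}r^{1+\kappa},
\end{equation}
with $C$ independent of $\gamma$. Under \textbf{(S)}, the left side of \eqref{eq:long} is zero.
\end{itemize}
\end{theorem}

From these we deduce the main result.

\begin{theorem}\label{thm:main}
Let $T=T(r)\to\infty$ as $r\to0$. Assume one of the following.
\begin{itemize}
\item[(i)] Either $d=2$ or $A>1+d/2$, and $T\leq\exp(r^{-\gamma_0})$, where $\gamma_0=\gamma_0(d,A)>0$.
\item[(ii)] $d\geq3$, $A\geq0$ is arbitrary, and $T\leq r^{-2-4/d+\varepsilon}$ for some $\varepsilon>0$.
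\end{itemize}
Then under $\bP$ the process $(X(Tt)/\sqrt T)_{t\geq0}$ converges weakly in $C([0,\infty),\R^d)$ to $\sqrt{2D}\,W$, where $W$ is a standard Brownian motion and
$$D=\frac{d+1}{4d}.$$
\end{theorem}

\begin{remark}
The theorem concerns the joint limit $r\to0$, $T\to\infty$, averaged over the environment. We do not let $T\to\infty$ at fixed $r$. For overlapping balls, the range obtained goes beyond $r^{-(d-1)}$ when $d=2$ or $d=3$, but not when $d\geq4$.
\end{remark}

Section~\ref{sec:prelim} collects standard tools. In Section~\ref{sec:passages} we cut trajectories into passages and define the regenerations, and in Section~\ref{sec:chain} we prove Theorem~\ref{thm:chain}. Theorem~\ref{thm:jumps} is proved in Section~\ref{sec:jumps} and Theorem~\ref{thm:main} in Section~\ref{sec:diffusion}. Section~\ref{sec:examples} verifies \textbf{(S)}.

\section{Preliminaries}\label{sec:prelim}
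In this section we fix conventions and state the known results that we use. Throughout, $r$ is small, $c$ and $C$ are positive constants depending only on $d$ and $A$, and $\bar r=(A+4)r$. Once $K=\lceil r^{-\gamma}\rceil$ is fixed, a quantity is called \emph{negligible} if it is at most $e^{-cK}$ for all small $r$. This property is preserved under multiplication by powers of $1/r$.

We use the Mecke formula \cite{LP} and the strong Markov property of the Poisson process \cite{Zuyev}. The latter says that if $\eta$ is revealed on an adaptively growing region (a stopping set), then conditionally on what was seen it remains Poisson on the complement. Consequently, the mean number of points found in a predictably chosen part of the region equals the mean of $\rho$ times the volume of that part. If this product is at most $\lambda$, the number is stochastically dominated by a Poisson variable of mean $\lambda$.

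\begin{theorem}[\cite{Wu}]\label{thm:wu}
Let $F$ be an integrable function of $\eta$. Suppose that $|F(\eta\cup\{y\})-F(\eta)|\leq a$ for all $y$ and $\eta$, and that the difference vanishes for $y$ outside a fixed set of volume $\lambda/\rho$. Then $\PP(|F-\E F|>t)\leq2\exp(-t^2/(4\lambda a^2))$ for $0\leq t\leq\lambda a$.
\end{theorem}

\begin{theorem}[\cite{Helland}]\label{thm:fclt}
Let $(\Delta_{N,k})_{k\geq0}$ be an array of martingale differences in $\R^d$. Suppose that for every $t,\varepsilon>0$ the sum of the first $Nt$ conditional covariance matrices, divided by $N$, tends to $t\Sigma$ in probability, and that $N^{-1}\sum_{k<Nt}\E[|\Delta_{N,k}|^2;|\Delta_{N,k}|>\varepsilon\sqrt N]\to0$. Then $N^{-1/2}\sum_{k<Nt}\Delta_{N,k}$ converges weakly, as a process, to Brownian motion with covariance $\Sigma$.
\end{theorem}

If $q$ is the collision point, $v$ the outgoing velocity and $\varphi$ its angle with the normal, then $d\mu=|\mathbb S^{d-1}|^{-1}\cos\varphi\,dq\,dv$. This measure is invariant under moving to the next collision and under time reversal. So is $\nu$, modulo integer translations, and $\nu$ has mass at most one. Almost every trajectory is defined for all times and avoids tangencies and intersections of spheres. Up to the factor $\PP(0\text{ uncovered})$, the law $\bP$ is the suspension of $\nu$ by the flight time. In particular, the environment seen from the particle is stationary under $\bP$.

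We shall use \emph{Kac's inequality}. Let $B$ be a set of collisions and $f\geq0$. The $\nu$-integral over $B$ of the sum of $f$ along the collisions before the return to $B$ is at most $\nu(f)$. Likewise, the $\nu$-integral over $B$ of the time integral of $f$ up to that return is at most $\int f\,d\bP$.

\begin{definition}
The \emph{random flight} $X^0$ moves with unit speed. At rate one its velocity $v$ is reflected off a ball with uniformly distributed impact parameter.
\end{definition}

The new velocity $v'$ has density proportional to $|v-v'|^{3-d}$. Hence
\begin{equation}\label{eq:cone}
\PP(v'\text{ lies within angle $\alpha$ of a given line})\leq C\alpha^{\min(2,d-1)}.
\end{equation}
Also $\E[v'-v\mid v]=-4v/(d+1)$. So $X^0+\frac{d+1}4\dot X^0$ is a martingale, the velocity autocorrelation is $e^{-4t/(d+1)}$, and $X^0(Tt)/\sqrt T$ converges to $\sqrt{2D}\,W(t)$ as $T\to\infty$.

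\section{Passages and their weights}\label{sec:passages}
In this section we cut trajectories at strongly dispersing collisions and give each piece a weight. The weight depends only weakly on distant pieces, and this allows us to define regenerations.

\subsection{The passages}
Let $\cD$ be the set of $x\in\R^d$ with $1\leq|x|\leq2$ that make an angle at most $1/10$ with the first basis vector.

\begin{definition}\label{def:passage}
A \emph{word} is a sequence $(\xi_0,\dots,\xi_n)$ in $\omega$ with consecutive entries distinct. An interior entry $\xi_j$ is a \emph{positive turn} if $\xi_{j-1}-\xi_j$ and $\xi_{j+1}-\xi_j$ both lie in $\cD$, and a \emph{negative turn} if both lie in $-\cD$. A \emph{passage} is a word without turns, with $n\geq1$, such that $\xi_1-\xi_0$ and $\xi_{n-1}-\xi_n$ lie in $\cD\cup-\cD$. Two passages may be joined when the last entry of one is the first entry of the other and this entry becomes a turn.

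A passage is \emph{simple} if $n=1$ and no other point of $\omega$ is within $3r$ of the segment $[\xi_0,\xi_1]$. We let $\cod(b,b')$ be the number of $a\in\omega\cap(b+\cD)\cap(b'+\cD)$ for which $(b,a)$ and $(a,b')$ are simple.
\end{definition}

At a turn, both adjacent flights are longer than $1/2$ and $\cos\varphi\geq1/2$. By Poincar\'e recurrence, almost every trajectory with a turn has infinitely many in both time directions. We consider only such trajectories in this section and the next. For a trajectory pointed at a turn, we number the turns by $\Z$ and let $e_i$ be the passage from turn $i$ to turn $i+1$. Time reversal exchanges $i$ and $-1-i$, so we put $i^*=\max(i,-1-i)$.

The \emph{clearance} of a flight is its distance from the balls other than the two that it joins. The \emph{regularity} $\delta_i$ of $e_i$ is the largest $\delta\leq r$ such that $e_i$ has at most $1/\delta$ flights, their lengths lie in $[\delta,1/\delta]$, and all its clearances and all its values of $\cos\varphi$ are at least $\delta$.

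\begin{lemma}\label{lem:regular}
For $t\leq r$ we have $\nu(\mathrm{turn},\ \delta_0<t)\leq Ct/r$.
\end{lemma}
\begin{proof}
By Kac's inequality, passages with more than $1/t$ flights have measure at most $t$, and for the other defects it suffices to estimate single collisions and flights. Flights longer than $1/t$ have measure at most $t$, and $\nu(\cos\varphi<t)\leq Ct^2$. By the Mecke formula, collision points within $t$ of a second ball have measure at most $C\rho r^{d-1}t\leq Ct$. This covers flights shorter than $t$. Any remaining flight with clearance below $t$ contains a full chord of a sphere of radius $r+t$ about some centre, on a line that misses the ball with that centre. Such lines have Liouville measure at most $Cr^{d-2}t$ for each centre, hence at most $Ct/r$ per unit volume.
\end{proof}

\subsection{The taut strings}
A \emph{taut string} of a word is a sequence of points $q_j$ in the closed balls about the $\xi_j$ which minimises $\sum_j|q_{j+1}-q_j|$, given its two end points. The problem is convex. Its solutions are characterised by the existence of vectors $|v_j|\leq1$ and numbers $\lambda_j\geq0$ with
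\begin{equation}\label{eq:kkt}
\langle v_j,q_{j+1}-q_j\rangle=|q_{j+1}-q_j|,\qquad v_j-v_{j-1}=\lambda_j\,\frac{q_j-\xi_j}{r},
\end{equation}
where $\lambda_j=0$ unless $q_j$ is on the sphere. A trajectory is a taut string, with $\lambda_j=2\cos\varphi_j$. At a turn every taut string has $\lambda_j>0$.

We call a taut string \emph{physical} along a passage if each segment of that passage leaves its first sphere transversally outwards, reaches its second sphere transversally from outside, and misses all other balls. By \eqref{eq:kkt}, a string that is physical along all its passages is a piece of a billiard trajectory.

\begin{lemma}\label{lem:contract}
Let a trajectory $(q_j)$ and a taut string $(q'_j)$ have the same word $e_a\cdots e_b$. For $a<i<b$ and every collision $j$ of $e_i$,
$$|q_j-q'_j|\leq r^{m/5}/\delta_i,\qquad m=\min(i-a,b-i).$$
If the final points agree, this holds for $a<i\leq b$ with $m=i-a$.
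\end{lemma}
\begin{proof}
Put $\Theta_j^-=\langle v_{j-1}-v'_{j-1},q_j-q'_j\rangle$ and $\Theta_j^+=\langle v_j-v'_j,q_j-q'_j\rangle$, so that $|\Theta_j^\pm|\leq4r$. Let $\tau_j$ and $\tau'_j$ be the lengths of the segments. As $q'_j$ lies in the ball, $\langle q_j-\xi_j,q_j-q'_j\rangle\geq|q_j-q'_j|^2/2$. Similarly $\lambda'_j\langle q'_j-\xi_j,q_j-q'_j\rangle\leq0$. Thus \eqref{eq:kkt} gives
\begin{equation}\label{eq:monotone}
\begin{aligned}
\Theta_j^+-\Theta_j^-&\geq r^{-1}\cos\varphi_j\,|q_j-q'_j|^2,\\
\Theta_{j+1}^--\Theta_j^+&=(\tau_j+\tau'_j)(1-\langle v_j,v'_j\rangle)\geq\tfrac12\tau_j|v_j-v'_j|^2 .
\end{aligned}
\end{equation}
At a turn, these two increments add up to at least $|q_j-q'_j|\,|v_j-v'_j|/\sqrt{2r}\geq r^{-2/5}|\Theta_j^+|$. Hence a positive value of $\Theta^-$ is multiplied by at least $r^{-2/5}$ from each turn to the next. Symmetrically, a negative value of $\Theta^+$ grows at this rate in backward time. It follows that $|\Theta_j^\pm|\leq4r\cdot r^{2(m-1)/5}$ on $e_i$, and the first line of \eqref{eq:monotone} gives the claim. If the final points agree, then all $\Theta_j^\pm\leq0$, and only the backward estimate is needed.
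\end{proof}

The inequalities \eqref{eq:monotone} hold for any word. They show that a trajectory with a given word is determined by its two end points, and also by its initial direction and its final point.

\subsection{The weights}
Consider a piece of trajectory. The Hessian of its length in the interior collision points, each constrained to its sphere, is the sum of a positive semidefinite matrix and the diagonal terms $2\cos\varphi_j/r$. Hence the critical length is a smooth function of the two end points. Let $\Gamma$ be its mixed second derivative along the two end spheres. Since $\cos\varphi\,dv$ is Lebesgue measure in the tangential velocity, $\mu$ has density $|\mathbb S^{d-1}|^{-1}|\det\Gamma|$ with respect to surface measure in the two end points. For a single flight of length $\tau$ we have $|\det\Gamma|=\tau^{1-d}\cos\varphi\cos\varphi'$. If the piece is divided at some of its collisions, and $H$ is the Hessian of the length in the division points, then eliminating these points one at a time gives Hill's formula
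\begin{equation}\label{eq:hill}
|\det\Gamma|=\frac{1}{\det H}\prod_{\text{parts}}|\det\Gamma_{\text{part}}|.
\end{equation}

Let $\Gamma_i$ be the mixed derivative for $e_i$. Let $G_i$ be the $2d\times2d$ Hessian of the critical length of $e_i$ in its two end points, taken in $\R^d$ and then projected on the tangent spaces of the spheres. The unprojected Hessian is a Schur complement of a positive semidefinite matrix, and the first and last flights of $e_i$ are longer than $1/2$. Therefore $0\leq G_i\leq C$, whatever the regularity of $e_i$.

Place $G_i$ in the block rows and columns $i,i+1$ of a bi-infinite matrix, sum over $i$, and multiply block row and block column $i$ by $(r/2\cos\varphi_i)^{1/2}$, where $\varphi_i$ now denotes the angle at turn $i$. The resulting block tridiagonal matrix $E$ has norm at most $Cr$. Define
\begin{equation}\label{eq:weight}
\ell_i=(d-1)\log\frac{2\cos\varphi_i}{r}+\tr[\log(I+E)]_{ii},\qquad w_i=|\det\Gamma_i|\,e^{-(\ell_i+\ell_{i+1})/2}.
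\end{equation}
These definitions respect time reversal. For a simple passage of length $\tau$,
\begin{equation}\label{eq:simple}
w_i=(1+O(r))\,(r/2\tau)^{d-1}(\cos\varphi_i\cos\varphi_{i+1})^{(3-d)/2}.
\end{equation}
We fix $c_*=c_*(d)$ so that $2c_*/\rho\leq w_i\leq C/\rho$ for every simple passage.

\begin{lemma}\label{lem:stable}
There is $C_1=C_1(d)\geq1$ with the following property. Suppose that a taut string is within $\varepsilon\leq\delta_i^{C_1}$ of the trajectory at every collision of $e_i$, and that its two end points on $e_i$ lie on their spheres. Then it is physical along $e_i$, and its values of $G_i$, $\log|\det\Gamma_i|$ and $\cos\varphi$ differ from those of the trajectory by at most $\delta_i^{-C_1}\varepsilon$.
\end{lemma}
\begin{proof}
Write $\delta=\delta_i$ and recall that $\delta\leq r$. The directions of the segments and the vectors $(q_j-\xi_j)/r$ change by at most $4\varepsilon/\delta$. So $\lambda'_j>0$ at the interior collisions, all points are on their spheres, and transversality and positive clearance persist. The interior Hessian has size at most $d/\delta$ and inverse of norm at most $C/\delta$. All entries of the Hessian of the length, and their first derivatives in the $q_j$, are bounded by a fixed power of $1/\delta$. The same is therefore true of the derivatives of the Schur complement $G_i$ and, by \eqref{eq:hill} applied to single flights, of the derivatives of $\log|\det\Gamma_i|$.
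\end{proof}

The \emph{window} of radius $k\geq1$ at $i$ is the word $e_{i-k}\cdots e_{i+k}$. It is \emph{safe} if each of its taut strings is physical along $e_i$. A window that contains a safe window with the same centre is safe. A window centred at a simple passage is always safe, because both ends of that passage are turns and the tube around it is empty.

Put $\theta=r^{1/(20(C_1+1))}$, and fix $k_*=k_*(d)\geq8$ with $\theta^{k_*}\leq r^3$.

\begin{lemma}\label{lem:window}
Let $k\geq k_*$ and suppose that $\delta_{i'}\geq\theta^k$ whenever $|i'-i|\leq k/2$. Then the window of radius $k$ at $i$ is safe, and every other trajectory with this window satisfies $|\log w'_i-\log w_i|\leq\theta^k$.
\end{lemma}
\begin{proof}
For $|i'-i|\leq k/2$, Lemma~\ref{lem:contract} allows us to apply Lemma~\ref{lem:stable} with $\varepsilon=r^{k/10}/\delta_{i'}$, and $\delta_{i'}^{-C_1}\varepsilon\leq r^{k/20}$. This proves safety. Now expand $\log(I+E)$ in \eqref{eq:weight}. For $\ell_i$ and $\ell_{i+1}$, the powers of $E$ up to $k/2$ involve only the passages just considered, and the higher powers contribute at most $C(Cr)^{k/2}$. So $\log w_i$ changes by at most $Cr^{k/20}\leq\theta^k$.
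\end{proof}

For $0\leq k<k_*$ let $W_i^{\leq k}$ equal $c_*/\rho$ if $e_i$ is simple, and $0$ otherwise. For $k\geq k_*$, let $W_i^{\leq k}$ be the infimum of $w_i$ over all trajectories with the same window of radius $k$ if that window is safe, and $0$ otherwise.\footnote{Infima of this kind, over Borel families, are universally measurable, which is all that we need.} Along a trajectory $W_i^{\leq k}$ increases with $k$. Its limit is $w_i$ almost surely, by Lemmas~\ref{lem:regular} and~\ref{lem:window} and the Borel--Cantelli lemma. Set $W_i^{(0)}=W_i^{\leq0}$ and $W_i^{(k)}=W_i^{\leq k}-W_i^{\leq k-1}$. Given $\omega$, the number $W_i^{(k)}$ is a function of $e_{i-k},\dots,e_{i+k}$ alone. For $k\geq1$ we give it the value $0$ on windows that no trajectory follows.

\begin{definition}\label{def:regen}
Given the trajectory, the \emph{marks} $k_i$ are independent, and $k_i=k$ with probability $W_i^{(k)}/w_i$. A positive turn, numbered $0$, is a \emph{regeneration} if $k_i\leq i^*$ for all $i\in\Z$. It is a \emph{candidate} if $k_i=0$ whenever $i^*<k_*$.
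\end{definition}

Thus a regeneration is a positive turn that is not straddled by any of the chosen windows. Every regeneration is a candidate, since marks avoid the values $1,\dots,k_*-1$. Lemmas~\ref{lem:regular} and~\ref{lem:window} give the first of the following bounds, and summing it over $k\geq k_*$ gives the second:
\begin{equation}\label{eq:marks}
\nu(\mathrm{turn},\ k_0>k)\leq Ck\theta^k/r\quad(k\geq k_*),\qquad \nu(\text{candidate, not a regeneration})\leq Cr^2.
\end{equation}
By \eqref{eq:simple}, a simple passage has mark $0$ with probability at least $c$. Up to a factor $1+O(r)$, this probability depends only on the length of the flight and its two angles.

\section{The regenerated system}\label{sec:chain}
In this section we show that the Liouville measure factorises exactly at a regeneration.

\begin{proof}[Proof of Theorem~\ref{thm:chain}]
\setcounter{step}{0}
Fix a typical $\eta$ and $b\in\omega$, and consider trajectories pointed at a positive turn on $b$. Let $2n\leq N\leq3n$. A \emph{future datum} is a chain of passages $e_0,\dots,e_{N-1}$ starting from $b$ with first step in $\cD$, together with a point $y$ on the last sphere. Call it \emph{safe} if every taut string of this chain that ends at $y$ is physical along $e_n,\dots,e_{N-1}$ and, when continued by the billiard dynamics, has a turn at $y$.

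For a trajectory, define $\ell_i^N$ as in \eqref{eq:weight}, after deleting the blocks of $E$ with index at least $N$. Set
$$\Phi^+=|\mathbb S^{d-1}|^{-1/2}\exp\Big(-\tfrac12\ell_n^N-\sum_{n<i<N}\ell_i^N\Big)\prod_{n\leq i<N}|\det\Gamma_i|.$$
Let $\chi^+$ be the infimum of $\Phi^+$ over all trajectories with a given future datum, if the datum is safe and such trajectories exist. Otherwise let $\chi^+=0$. On future data together with marks $k_i\leq i$, $0\leq i<n$, let $\fm^+$ be the measure with density
$$\chi^+\prod_{0\leq i<n}W_i^{(k_i)}$$
with respect to counting measure and surface measure in $y$. The density is well defined because all the windows involved lie inside the datum. Define $\Phi^-$, $\chi^-$ and $\fm^-$ by time reversal. The two measures have the same mass, which we call $h_{n,N}(b)$.

\begin{step}\label{step:product}
As $n\to\infty$, the total variation distance between $\fm^-\otimes\fm^+$ and the image of $\mu|_{R_b}$ tends to zero.
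\end{step}
Take a past and a future with positive densities, and a taut string of the joined word with the two given end points. For $i^*<n$ the string is physical along $e_i$, because $W_i^{(k_i)}>0$ forces either a simple passage or a safe window. Along the other passages it is physical by the safety of the data. So the string is a piece of trajectory, and its two ends are turns. Thus $\fm^-\otimes\fm^+$ is carried by data that come from trajectories.

The data determine the trajectory. We compute the density of $\mu$ from \eqref{eq:hill}, dividing at the turns $|i|<N$. Here $\log\det H$ is the sum of the $\ell_i$ with $|i|<N$, computed with $E$ truncated on both sides. A truncation at distance $j$ from $i$ changes $\ell_i$ by at most $C(Cr)^j$. So the density is $(1+o(1))\Phi^-\Phi^+\prod_{i^*<n}w_i$, uniformly over trajectories. The probabilities of the marks cancel the factors $w_i$. Let $R_{b,n}$ be the event that $k_i\leq i^*$ for $i^*<n$. We have shown that $\fm^-\otimes\fm^+$ has density
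$$(1+o(1))\,\frac{\chi^-\chi^+}{\Phi^-\Phi^+}\leq1+o(1)$$
with respect to the image of $\mu|_{R_{b,n}}$.

Since $R_{b,n}$ decreases to $R_b$, it remains to show that $\chi^\pm/\Phi^\pm\to1$ almost everywhere. By Lemma~\ref{lem:regular}, almost every trajectory has $\delta_i\geq i^{-2}$ for large $i$. By the second part of Lemma~\ref{lem:contract}, every taut string with its future datum is within $Cn^2r^{n/10}$ of it on the passages $n/2\leq i<N$. Lemma~\ref{lem:stable} applies to these passages. The next flight of the string is also exponentially close to that of the trajectory, and $\delta_N\geq N^{-2}$, so it ends on the same ball. Hence the datum is safe for large $n$. Expanding $\log(I+E)$ as in Lemma~\ref{lem:window} shows that $\log\Phi^+$ varies by at most $n^Cr^{cn}$ among trajectories with this datum. This proves the claim.

\begin{step}
Statements (a) and (b) hold.
\end{step}
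Statement (a) follows from time reversal and Poincar\'e recurrence. By Step~\ref{step:product}, the future $(e_i,k_i)_{i\geq0}$ and the past $(e_i,k_i)_{i<0}$ are independent under $P_b$. On $R_b$, whether a turn $j>0$ is a regeneration depends only on the future, because the conditions $k_i\leq j-1-i$ for $i<0$ hold automatically. Similarly, the earlier regenerations depend only on the past. This proves the independence in (b).

Fix a sequence of $n$ excursions from $b$ to $b'$, and move the distinguished collision to its end. This preserves $\mu$, and it turns the event that these are the first $n$ excursions into an event of the past on $R_{b'}$. Independence under $P_{b'}$ then gives the Markov property.

\begin{step}
Statement (c) holds.
\end{step}
We may assume that $\pi(b)>0$. By Step~\ref{step:product}, $h_{n,N}(b)\to\sqrt{\pi(b)}$, and likewise for $b'$. Let $a$ be one of the centres counted by $\cod(b,b')$. Take a future from $b'$ with parameters $(n,2n+2)$, and prefix the passages $(b,a)$ and $(a,b')$, both with mark $0$. This gives a future from $b$ with parameters $(n+2,2n+4)$.

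Prefixing preserves safety and takes the infimum in $\chi^+$ over fewer trajectories. For almost every datum such trajectories exist, by the first paragraph of Step~\ref{step:product}, since $\fm^-\neq0$ at $b$. So the prefixed futures have $\fm^+$-mass at least $(c_*/\rho)^2h_{n,2n+2}(b')$. Let $n\to\infty$. With $P_b$-probability at least $(c_*/\rho)^2\sqrt{\pi(b')/\pi(b)}$, the trajectory begins with $b,a,b'$ and regenerates on $b'$. The turn on $a$ is negative, so this is the next regeneration. Summing over $a$ gives (c).
\end{proof}

\section{The jump processes}\label{sec:jumps}
In this section we prove Theorem~\ref{thm:jumps}. The random flight is used only over short stretches of time, on which recollisions are rare.

\subsection{The averaged jump process}
We realise the random flight with a new environment for each flight. Let $\eta_1,\eta_2,\dots$ be independent copies of $\eta$. Flight $j$ starts at $q_{j-1}$ and ends at $q_j$, where it is reflected. Here $q_j$ is its first contact with a ball centred at a point $b_j\in\eta_j\setminus B(q_{j-1},r)$. The \emph{zone} $Z_j$ is the $\bar r$-neighbourhood of the flight, and $\zeta_j=\eta_j\cap Z_j$. We also speak of the zones of a mechanical trajectory. The restriction of $\eta$ to them determines the trajectory, the regularity of its passages, and which passages are simple.

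\begin{lemma}\label{lem:coupling}
Let $\eta$ be revealed on a stopping set $\cK$ which is covered by $J$ tubes of radius $2\bar r$ about lines. Suppose that $\cK$ contains at most $J$ points of $\eta$, together with the balls of radius $Ar$ about them. Let the particle be at $q_0$, with $B(q_0,r)\subset\cK$, and suppose that its open forward ray misses the balls of radius $r$ about the revealed points. Let $Z_\infty$ be the $\bar r$-neighbourhood of that ray. Then the particle can be coupled with the random flight so that, outside an event of probability
$$\rho|Z_\infty\cap\cK|+Cm(m+J)\,r\log(1/r),$$
their first $m$ flights agree, $\eta\cap(Z_1\setminus\cK)=\zeta_1$, and $\eta\cap Z_j=\zeta_j\cup\{b_{j-1}\}$ for $2\leq j\leq m$.
\end{lemma}
\begin{proof}
For $j\leq m+1$, define $\eta$ to be $\eta_j$ on the part of $Z_j$ that lies outside $\cK$ and the earlier zones. By the strong Markov property this produces the correct law. Suppose that no point of any $\zeta_j$ lies in $\cK$ or in another zone, apart from $b_j\in Z_{j+1}$, and that no revealed point lies in a zone $Z_j$ with $j\geq2$. Then $b_j\in\omega$, since $B(b_j,Ar)\subset Z_j\cap Z_{j+1}$, and all the conclusions hold.

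Let $j\geq2$. If the point $y$ is known before flight $j-1$, then \eqref{eq:cone} and the bounded density of the length of flight $j-1$ give
\begin{equation}\label{eq:point}
\PP(y\in Z_j)\leq C\,\E\min(1,r/|y-q_{j-1}|)\leq Cr\log(1/r).
\end{equation}
The same bound holds for the sum over $y\in\zeta_{j-1}\setminus\{b_{j-1}\}$, since these points have intensity at most $\rho$ in $Z_{j-1}$ and are independent of the reflection at $q_{j-1}$. Next let $V$ be an earlier zone or one of the $J$ tubes, and let $\alpha$ be its angle with flight $j$. By \eqref{eq:cone}, the mean number of points of $\zeta_j$ in $V$ is
$$\rho\,\E|Z_j\cap V|\leq C\,\E\min(1,r/\sin\alpha)\leq Cr\log(1/r).$$
Each $\zeta_j$ has bounded mean size, and $\zeta_1$ meets $\cK$ with probability at most $\rho|Z_\infty\cap\cK|$. Summing these estimates proves the lemma.
\end{proof}

A \emph{pattern} is a positive turn with $k_*$ simple passages on each side. Whatever its past, the random flight produces a pattern within its next $2k_*+3$ flights with probability at least $c$. Indeed, it suffices that all but the first of these flights go back and forth along the first coordinate axis, with suitable directions and lengths, and that their zones contain no further points.

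\subsection{Approximation of typical jumps}
\begin{proof}[Proof of Theorem~\ref{thm:jumps}(b)]
By monotonicity we may assume that $t\leq\log^2r$. Apply Lemma~\ref{lem:coupling} with $m=\lfloor t/2\rfloor$ and $\cK=B(0,r)$, which contains no point of $\eta$ with probability $1-O(r)$. Outside probability $Ce^{-ct}$, these flights last less than $t$ and contain $ct$ disjoint patterns. Given the trajectory, the patterns are candidates independently, each with probability at least $c$. By \eqref{eq:marks}, outside probability $Ctr^2$ all candidates in $[0,t]$ are regenerations.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:jumps}(a)]
Let $z$ be a collision on the ball about $0$, drawn from the normalised Liouville measure of the whole sphere. Write $\rho\int_{R_0}f\,d\mu=\E_zF(\eta,z)$, where $F$ includes the average over the marks, and $F=0$ if $0\notin\omega$ or the collision point is covered. By the Mecke formula, $F$ has mean $\nu(f;R)$.

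Fix a large $m$. Form $F_0$ from $F$ by replacing regenerations with candidates, discarding excursions of more than $m-k_*-2$ flights, and dropping the factor $1+O(r)$ in \eqref{eq:simple}. By \eqref{eq:marks} and Kac's inequality, the mean of $|F-F_0|$ is at most $Cmr+C/m$. The function $F_0$ depends on $\eta$ only through its restriction to the stopping set $Z(\eta,z)$ formed by the zones of $m$ flights in each time direction. It suffices to show that the variance of $\E_zF_0$ tends to zero.

Take independent copies $(\eta',z')$ and $(\eta'',z'')$, with stopping sets $Z'$ and $Z''$. Let $\eta$ equal $\eta'$ on $Z'$ and $\eta''$ elsewhere. Given $z'$ and $z''$, this is a Poisson process. We have $F_0(\eta,z')=F_0(\eta',z')$. We also have $F_0(\eta,z'')=F_0(\eta'',z'')$, unless $Z'\cap Z''$ contains a point of $\eta'\cup\eta''$. So the variance is at most twice the probability of this last event.

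Each of $Z'$ and $Z''$ is the union of a forward and a backward half. By Lemma~\ref{lem:coupling}, each half, together with the points in it, is within $o(1)$ in total variation of its analogue for a random flight started on the sphere. Consider two independent such flights. The zones of the first contain on average $O(m)$ points, and with probability $1-o(1)$ all of them satisfy $|y|\geq\sqrt r$. By \eqref{eq:cone} and \eqref{eq:point}, such a point lies in a zone of the second flight with probability at most $C\sqrt r+Cmr\log(1/r)$. Hence the variance tends to zero, uniformly in $f$.
\end{proof}

\subsection{Long jumps}\label{sec:long}
A long excursion must either meet many scatterers quickly or linger among a few. We treat the two possibilities in turn. With a constant $C_2$ to be chosen in the next proof, set
$$M=C_2K^2,\qquad t_*=r^{-\kappa}M^{-8}.$$
We take $\gamma$ so small that all the powers of $K$ below are dominated by the accompanying powers of $r$.

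Call a pattern \emph{promising} if $\delta_i\geq r^3$ whenever $i^*<K$. Let $\mathcal F$ be the set of turns with $k_i>i^*$ for some $i^*>K/2$. By Lemma~\ref{lem:window} and \eqref{eq:marks},
\begin{equation}\label{eq:promising}
\begin{gathered}
\PP(k_i\leq i^*\text{ for all }i^*\leq K/2\mid\text{trajectory})\geq c\quad\text{at a promising pattern},\\
\nu(\mathcal F)\text{ is negligible}.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:many}
Outside an event of negligible $\bP$-probability, the following holds for all $t\leq t_*$. If the particle hits $M$ distinct scatterers during $[0,t]$, then it regenerates in $(0,t]$.
\end{lemma}
\begin{proof}
We reveal $\eta$ along the trajectory, and stop at time $t_*$ or when $M$ points have been found. The origin and the points found so far are called \emph{known}. We first reveal $B(0,\bar r)$. Whenever a point is found, we reveal the ball of radius $Ar$ about it, and so learn whether it belongs to $\omega$. Apart from this, we alternate between \emph{waiting}, when only the $r$-neighbourhood of the trajectory is revealed, and \emph{trials}, when its zones are revealed. Every completed flight runs within $r$ of a segment between known points. So the revealed set is always covered by at most $M^2$ tubes of radius $2\bar r$, whose axes are the lines through two known points and the line of the current flight.

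Put $\ell=r(rM)^{-1/d}$. Points found in the initial ball or in the balls of radius $Ar$ are called \emph{spoiled}. A new point touched while waiting is also called spoiled if one of the following holds: it lies within $\ell$ of a known point; the ray reflected from it meets the $r$-ball about an earlier known point; or that ray makes an angle less than $M^3r$ with one of the axes. These conditions are predictable. The moving ball $B(X(t),r)$ sweeps out intensity at rate at most one. By \eqref{eq:cone}, the total intensity of the spoiled locations is therefore at most
$$C\rho M\ell^d+Ct_*M(r/\ell)^{\kappa d}+Ct_*M^2(M^3r)^{\kappa d}\leq C.$$
So, outside a negligible event, at most $K$ points are spoiled.

A trial begins whenever, while waiting, the particle touches a new unspoiled point that belongs to $\omega$. A new unspoiled point outside $\omega$ is followed at once by a spoiled one. The trial lasts for $m=C_3K$ flights, and is abandoned if more than $C_4K$ new points are found in its zones. It \emph{succeeds} if it contains a promising pattern together with all the passages $i^*<K$ of that pattern.

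For the random flight, success has probability at least $c$ when $C_3$ and $C_4$ are large. Indeed, a pattern occurs at the middle of the trial with probability at least $c$. With probability close to one, there are more than $K+1$ turns on either side of it and at most $C_4K$ points in the zones. Some passage has regularity below $r^3$ with probability at most $Cmr^2$. At the start of a trial, Lemma~\ref{lem:coupling} applies with $J=M^2$ and
$$\rho|Z_\infty\cap\cK|\leq\rho M^2\cdot Cr^d/(M^3r)\leq C/M.$$
So every trial succeeds with probability at least $c/2$, conditionally on all that precedes it.

Suppose that $M$ scatterers have been hit by time $t\leq t_*$. Then $M$ points have been found by that time. Each trial accounts for at most $C_4K+2$ of them, and at most $2K$ remain. If $C_2$ is large, at least $K$ trials have been completed. Outside a negligible event, $cK$ of the first $K$ trials succeed. Their passages are disjoint, so their marks are conditionally independent. By \eqref{eq:promising}, outside a negligible event one of these patterns is a regeneration.
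\end{proof}

To deal with lingering, define for $b,b'\in\omega$
$$g(b,b')=\big(1+2(|b-b'|-2r)_+/r\big)^{-1}.$$

\begin{itemize}
\item[\textbf{(S)}] Sparse traps.\\
There are $\beta>0$ and a translation invariant rule which declares some points of $\eta$ \emph{wild}, by looking at $\eta$ within distance $1/4$, with the following properties. Wild points have intensity at most $Cr^\beta$. For every $N$ and every set $\cS\subset\omega$ of at most $r^{-\beta}$ points, none of them wild,
\begin{equation}\label{eq:S}
\sum\prod_{j<N}g(\xi_j,\xi_{j+1})\leq r^{-2}\exp(-r^{\kappa/2}N),
\end{equation}
where the sum is over the words $(\xi_1,\dots,\xi_N)$ in $\cS$ that some trajectory follows.
\end{itemize}

Call a time $t$ \emph{slow} if fewer than $M$ distinct scatterers are hit during $[t,t+t_*]$. Call $t$ \emph{exceptional} if a flight longer than $K$ meets this interval, or if the conclusion of Lemma~\ref{lem:many} fails for the trajectory started at time $t$. When \textbf{(S)} is assumed, we also call $t$ exceptional if it is slow and no wild scatterer is hit during $[t,t+t_*]$.

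\begin{lemma}\label{lem:exceptional}
The probability that time $0$ is exceptional is negligible, and $\bP(0\text{ is slow})\leq K^Cr$.
\end{lemma}
\begin{proof}
The second claim follows from Lemma~\ref{lem:coupling} with $m=M$. For the first, cut a tube of radius $r$ into pieces of unit length. Each piece contains a point of $\omega$ with probability at least $c$, and alternate pieces are independent. By stationarity, a flight longer than $K$ meets $[0,t_*]$ with negligible probability. In view of Lemma~\ref{lem:many}, only the last type of exception remains.

Consider a parallel beam which follows a word $(\xi_1,\dots,\xi_N)$. We use the standard evolution of wave fronts \cite{SC}. The curvature operator $\mathcal B$ stays positive semidefinite. A reflection preserves the cross-sectional area and adds to $\mathcal B$ a positive operator with largest eigenvalue $2/(r\cos\varphi)$. A flight of length $\tau$ multiplies the area by $\det(I+\tau\mathcal B)$, which after a reflection is at least $1+2\tau/r$. By \eqref{eq:monotone}, each point of the last sphere is reached by at most one ray. So the initial cross-section of the beam has area at most $Cr^{d-1}\prod_{j<N}g(\xi_j,\xi_{j+1})$.

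By translation invariance we may average the starting point over the unit cube. If time $0$ is slow and the flights are at most $K$ long, the first $N=\lfloor t_*/K\rfloor$ collisions take place in a set $\cS$ of fewer than $M$ centres within $3MK$ of the origin. Outside a negligible event there are at most $r^{-CM}$ such sets. By \eqref{eq:S}, those without wild points contribute at most $r^{-CM}\exp(-r^{\kappa/2}N)$, which is negligible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:jumps}(c)]
Let $\tau$ be the duration of the first excursion. Let $\cN_1\subset R$ be the event that the exceptional times in $[0,\tau]$ have Lebesgue measure at least one. By Kac's inequality and Lemma~\ref{lem:exceptional}, $\nu(\cN_1)$ is negligible. We work outside $\cN_1$, so every unit interval in $[0,\tau]$ contains a time that is not exceptional.

Let $t$ be such a time. Between $t$ and $\min(t+t_*,\tau)$ the particle hits at most $M$ scatterers, with flights at most $K$ long. Its path there has diameter at most $L_0=2MK$. Moreover, if $t+t_*<\tau$, then $t$ is slow. It follows that $\diam\leq2L_0(\tau/t_*+1)$. If $\diam>L$, then $\tau\geq4t_*$ and the slow times fill at least half of $[0,\tau]$. Hence $\diam$ is at most $CL_0/t_*$ times the measure of the slow times in $[0,\tau]$. By Kac's inequality, the left side of \eqref{eq:long} with $\cN=\cN_1$ is at most
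$$CL_0\,t_*^{-1}\,\bP(0\text{ is slow})\leq K^Cr^{1+\kappa}.$$

Now assume \textbf{(S)}. Up to time $\tau-t_*-1$ the particle stays within $L_0+2$ of a wild point, and the rest of the excursion has diameter at most $4L_0$. Suppose that $\diam>L$. Consider the first times at which the particle is at distance $4jL_0$ from its starting point, for $j=1,\dots,K$. They yield $K$ wild points in $B(0,2L)$ at mutual distance at least one. By the Mecke formula, such points exist with probability at most $(CL^dr^\beta)^K$. Since $\pi\leq1/\rho$, the Cauchy--Schwarz inequality shows that the corresponding subset $\cN_2$ of $R$ has negligible $\nu$-measure. Take $\cN=\cN_1\cup\cN_2$.
\end{proof}

\section{The diffusion coefficient}\label{sec:diffusion}
In this section we prove Theorem~\ref{thm:main}. Theorem~\ref{thm:jumps}(a) shows that the local drift of the chain is small. The main task is to show that its accumulated effect is also small on the diffusive scale.

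Let $\nu_R=\nu(\,\cdot\mid R)$, and let $Y_0,Y_1,\dots$ be the centres at the successive regenerations. By Theorem~\ref{thm:chain}, the environment $\eta-Y_n$ seen from the chain is a stationary reversible Markov chain under $\nu_R$. We write $P$ for its transition operator and $u(b)$ for $u(\eta-b)$. Its Dirichlet form is
$$\cE(u)=\langle u,(I-P)u\rangle=\tfrac12\nu_R\big((u(Y_1)-u(Y_0))^2\big).$$
Let $\diam_n$ be the diameter of the $n$th excursion, and set
$$\Delta_n=(Y_{n+1}-Y_n)\one_{\{\diam_n\leq L\}},\qquad\psi(b)=E_b\Delta_0,$$
where $E_b$ denotes expectation under $P_b$. The truncation respects time reversal. Let $\hat\tau_n$ be the least length of a broken line through the closed balls of the $n$th excursion. It depends only on the excursion. As trajectories are taut, it differs from the true duration by at most $4r$. Put $\Sigma_r=\nu_R(\Delta_0\Delta_0^{T})$ and $\bar\tau_r=\nu_R(\hat\tau_0)$.

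\begin{lemma}\label{lem:moments}
We have $\nu(R)\geq c$ and $1\leq\bar\tau_r\leq C$. As $r\to0$, the variables $\hat\tau_0$ and $\diam_0^2\one_{\{\diam_0\leq L\}}$ are uniformly integrable under $\nu_R$, and
$$|\psi(Y_0)|^2,\qquad E_{Y_0}(\Delta_0\Delta_0^T)-\Sigma_r,\qquad E_{Y_0}\hat\tau_0-\bar\tau_r$$
tend to zero in $L^1(\nu_R)$.
\end{lemma}
\begin{proof}
Theorem~\ref{thm:jumps}(b) gives $\nu(R)\geq c$. With Kac's inequality it also gives $\nu((\tau-t)_+;R)\leq Ce^{-ct}+\sqrt r$. Since $\diam_0\leq\tau+2r$ and $L^2\sqrt r\to0$, uniform integrability follows. An excursion contains two flights of length nearly one or more, so $\hat\tau_0\geq1$. Finally $\nu_R(\Delta_0)=0$ by time reversal. The three limits now follow from Theorem~\ref{thm:jumps}(a), applied to truncations.
\end{proof}

Tile $\R^d$ by cubes $Q_z$, $z\in\Z^d$, of side $s$, and let $U_z$ be the union of $Q_z$ and the cubes that touch it. We fix $s=s(d)$, with $1/s$ an integer, so small that $|(b+\cD)\cap(b'+\cD)|\geq|\cD|/2$ for all $b,b'\in U_0$.

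\begin{lemma}\label{lem:cubes}
There are $c_1>0$ and $\varepsilon_r\to0$ such that, outside a negligible event, the following hold. Each cube in $U_0$ contains between $\rho s^d/2$ and $2\rho s^d$ points of $\omega$, and all but $\varepsilon_r\rho^2$ pairs $b,b'\in\omega\cap U_0$ satisfy $c(b,b')\geq c_1\rho^{-2}$.
\end{lemma}
\begin{proof}
Adding a point $y$ to $\eta$ changes at most $C$ points of $\omega$, all within $Ar$ of $y$. So the first claim follows from Theorem~\ref{thm:wu}. For the second, by Theorem~\ref{thm:chain}(c) it suffices to show that $\pi(b)\geq c/\rho$ for all but $o(\rho)$ centres, and that $\cod(b,b')\geq c\rho$ for all but $o(\rho^2)$ pairs.

Let $\cY_b$ be the set of promising patterns on $b$ whose passages $i^*\leq K$ all occur within time $K^2$ of the turn, and let $\cY=\bigcup_b\cY_b$. By Lemma~\ref{lem:regular} and Kac's inequality, $\nu(R\setminus\cY)\leq CKr^2+C/K$. Set
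$$F=\rho^{-1}\sum_{b\in\omega\cap U_0}\big(\nu(R)-\rho\mu(\cY_b)\big)_+ .$$
Theorem~\ref{thm:jumps}(a) with $f=1$ shows that $\E F\to0$. Adding $y$ can affect membership of $\cY_b$ only for trajectories that cross the sphere of radius $2\bar r$ about $y$ within time $K^2$ of the turn. The Liouville measure of the crossings is at most $C/\rho$, and each crossing is within time $K^2$ of at most $CK^2$ turns. So Theorem~\ref{thm:wu} applies with $a=CK^2/\rho$ and $\lambda=C\rho K^{2d}$. It gives $F\leq\E F+r^{1/10}$ outside a negligible event. By \eqref{eq:promising} and Markov's inequality, outside a negligible event we also have $\pi(b)\geq c\mu(\cY_b)-r/\rho$ for all $b\in\omega\cap U_0$. This proves the bound on $\pi$.

For the pairs, add two fixed distinct points $b,b'\in U_0$ to $\eta$. For $a\in(b+\cD)\cap(b'+\cD)$, let $V_a$ be the $\bar r$-neighbourhood of $[b,a]\cup[a,b']$. A point $a\in\eta$ is counted by $\cod(b,b')$ if $V_a$ contains no point other than $a$, $b$ and $b'$. We have $\rho|V_a|\leq C$, and $\rho|V_a\cap V_{a'}|\to0$ for almost all $a,a'$. By the Mecke formula and Chebyshev's inequality, there is $c_2>0$ such that $\cod(b,b')\geq c_2\rho$ with probability tending to one. Hence
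$$F'=(\rho+|\omega\cap U_0|)^{-2}\sum_{b\neq b'\in\omega\cap U_0}\big(c_2-\cod(b,b')/\rho\big)_+$$
has mean tending to zero. The flights along a simple passage have Liouville measure at least $c\rho^{-2}$. Counting crossings of the same sphere as before, we see that adding $y$ creates or destroys at most $C\rho$ simple passages. It therefore changes $F'$ by at most $C/\rho$. Theorem~\ref{thm:wu} with $\lambda=C\rho$ completes the proof.
\end{proof}

The next estimate takes the place of the spectral gap of a finite chain.

\begin{lemma}\label{lem:drift}
Let $\varepsilon>0$. For $r$ sufficiently small, every bounded $u$ satisfies
$$|\langle\psi,u\rangle|\leq\varepsilon\,\cE(u)^{1/2}+e^{-cK}\|u\|_\infty .$$
\end{lemma}
\begin{proof}
Call $z$ \emph{good} if the conclusions of Lemma~\ref{lem:cubes} hold in $U_z$. Call $b,b'$ \emph{adjacent} if $c(b,b')\geq c_1\rho^{-2}$. A centre $b\in Q_z$ is a \emph{core point} if $z$ is good and $b$ is adjacent to all but $\sqrt{\varepsilon_r}\rho$ centres in $U_z$. A good cube has at most $\sqrt{\varepsilon_r}\rho$ other centres, so $\nu_R(Y_0\text{ is not a core point})\to0$. Let $\bar u$ be constant on each cube, equal to the average of $u$ over the core points if the cube is good, and to zero otherwise.

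Two core points $b,b'$ in equal or neighbouring cubes $Q_z,Q_{z'}$ are both adjacent to at least $c\rho$ centres $a\in Q_z$. Average the inequality $(u(b)-u(b'))^2\leq2(u(b)-u(a))^2+2(u(a)-u(b'))^2$ over these $a$, and sum over $b$ and $b'$. This gives
$$\rho^{-2}\sum_{\text{core }b\in Q_z,\ b'\in Q_{z'}}(u(b)-u(b'))^2\leq C\sum_{a,b\in U_z}c(a,b)(u(a)-u(b))^2 .$$
The right side has mean at most $C\cE(u)$. Since $\pi\leq1/\rho$, we obtain for neighbouring $z,z'$
\begin{equation}\label{eq:poincare}
\nu_R\big((u-\bar u)^2(Y_0);\,Y_0\text{ core}\big)\leq C\cE(u),\qquad
\E\big[(\bar u(Q_z)-\bar u(Q_{z'}))^2;\,z,z'\text{ good}\big]\leq C\cE(u).
\end{equation}

By time reversal, $-2\langle\psi,u\rangle=\nu_R(\Delta_0(u(Y_1)-u(Y_0)))$. Fix a large constant $L_1$. Let $\tilde\Delta$ equal $\Delta_0$ if $|\Delta_0|\leq L_1$ and both $Y_0$ and $Y_1$ are core points, and let it be zero otherwise. Using time reversal again, $-2\langle\psi,u\rangle$ equals
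\begin{equation}\label{eq:three}
\nu_R\big((\Delta_0-\tilde\Delta)(u(Y_1)-u(Y_0))\big)-2\nu_R\big(\tilde\Delta\,(u-\bar u)(Y_0)\big)+\nu_R\big(\tilde\Delta\,(\bar u(Y_1)-\bar u(Y_0))\big).
\end{equation}
By Lemma~\ref{lem:moments} we can choose $L_1$ so that $\|\Delta_0-\tilde\Delta\|_2\leq\varepsilon/2$ for small $r$. The first term is then at most $\varepsilon\,\cE(u)^{1/2}$.

The function $E_{Y_0}\tilde\Delta$ is bounded by $L_1$ and vanishes off the core points. It tends to zero in $L^1$ by Theorem~\ref{thm:jumps}(a), because $\Delta_0\one_{\{|\Delta_0|\leq L_1\}}$ has mean zero. By \eqref{eq:poincare}, the second term is $o(1)\cE(u)^{1/2}$.

Up to a bounded factor, the third term is the finite sum
$$\sum_z\E\big[J_z\,(\bar u(Q_z)-\bar u(Q_0))\big],\qquad J_z=\sum_{b\in Q_0}\int_{R_b}\tilde\Delta\,\one_{\{Y_1\in Q_z\}}\,d\mu .$$
Here $|J_z|\leq CL_1$. By Theorem~\ref{thm:jumps}(a), the Mecke formula and the law of large numbers for $\eta$, we have $J_z-\E J_z\to0$ in $L^1$, and hence in $L^2$. By stationarity $\bar u(Q_z)-\bar u(Q_0)$ has mean zero, so we may replace $J_z$ with $J_z-\E J_z$. Fix a lattice path from $0$ to $z$. On the event that all its cubes are good, \eqref{eq:poincare} bounds the contribution by $o(1)\cE(u)^{1/2}$. The complementary event is negligible and contributes at most $e^{-cK}\|u\|_\infty$.
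\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\setcounter{step}{0}
In case (i), condition \textbf{(S)} holds by Section~\ref{sec:examples}. We fix a small $\gamma$ and put $\gamma_0=\gamma/2$. In case (ii) we have $T\leq r^{-2-2\kappa+\varepsilon}$, and we choose $\gamma$ small in terms of $\varepsilon$. Fix a time horizon $t_0$ and let $N=\lceil2t_0T\rceil$. In both cases $NLe^{-cK}\to0$. By Lemma~\ref{lem:moments} we may pass to a subsequence of radii along which $\Sigma_r\to\Sigma$ and $\bar\tau_r\to\bar\tau$. These limits do not depend on the choice of $T$. Steps~\ref{step:drift} and~\ref{step:chain} take place under $\nu_R$.

\begin{step}\label{step:drift}
$N^{-1/2}\max_{n\leq N}|\sum_{k<n}\psi(Y_k)|\to0$ in probability.
\end{step}
We argue for each coordinate separately. Let $u$ solve $u/N+(I-P)u=\psi$, so that $\|u\|_\infty\leq NL$. Pairing the equation with $u$ and applying Lemma~\ref{lem:drift} gives
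$$\|u\|_2^2/N+\cE(u)\to0.$$
Put $f=(I-P)u$, so that $\|f\|_2^2\leq2\cE(u)$. The variables $u(Y_{k+1})-Pu(Y_k)$ are martingale differences with variance at most $2\cE(u)$. By reversibility, the variables $u(Y_k)-Pu(Y_{k+1})$ have the same property in reversed time. The two add up to $f(Y_k)+f(Y_{k+1})$. Doob's inequality therefore gives
$$\nu_R\Big(\max_{n\leq N}\Big|\sum_{k<n}f(Y_k)\Big|^2\Big)\leq CN\cE(u)=o(N).$$
The remaining term $N^{-1}\sum_{k<N}|u(Y_k)|$ has mean at most $\|u\|_2=o(\sqrt N)$.

\begin{step}\label{step:chain}
The process $(Y_{\lfloor Nt\rfloor}-Y_0)/\sqrt N$, $t\leq1$, converges to Brownian motion with covariance $\Sigma$. Moreover, in probability,
$$\max_{n<N}\diam_n=o(\sqrt N),\qquad\max_{n\leq N}\Big|\sum_{k<n}\hat\tau_k-n\bar\tau\Big|=o(N).$$
\end{step}
By Theorem~\ref{thm:chain}(b), the variables $\Delta_k-\psi(Y_k)$ are stationary martingale differences. Lemma~\ref{lem:moments} verifies both hypotheses of Theorem~\ref{thm:fclt}. Together with Step~\ref{step:drift}, this proves convergence for the sums of the $\Delta_k$.

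By Theorem~\ref{thm:jumps}(c) and stationarity, outside probability $CNe^{-cK}$ none of the first $N$ regenerations belongs to $\cN$. In case (i), none of these excursions then has diameter above $L$. In case (ii), the diameters above $L$ have expected sum at most $CNK^Cr^{1+\kappa}=o(\sqrt N)$. So the truncation can be removed. The diameters below $L$ have maximum $o(\sqrt N)$, by the uniform integrability of their squares.

For the last claim, truncate $\hat\tau_k$ at a large constant. The error is small in $L^1$ by uniform integrability. Subtracting the conditional means leaves a martingale with bounded increments, and the conditional means are close to $\bar\tau$ in $L^1$ by Lemma~\ref{lem:moments}.

\begin{step}\label{step:transfer}
Under $\bP$, the process $X(Tt)/\sqrt T$, $t\leq t_0$, converges to Brownian motion with covariance $\Sigma/\bar\tau$.
\end{step}
By Theorem~\ref{thm:jumps}(b), the time of the first regeneration after $0$ is tight as $r\to0$. Seen from that regeneration, the law of the system is $\nu_R$ weighted by the duration of the preceding excursion. This duration is $\hat\tau_{-1}+O(r)$. By Theorem~\ref{thm:chain}(b) and time reversal, the conditional mean of $\hat\tau_{-1}$, given $\eta$, $Y_0$ and the future excursions, is $E_{Y_0}\hat\tau_0$. By Lemma~\ref{lem:moments} this is asymptotically constant in $L^1$. Hence the law of the future excursions is within $o(1)$ of their law under $\nu_R$, in total variation. During the $n$th excursion the particle stays within $\diam_n+r$ of $Y_n$, and the durations differ from the $\hat\tau_n$ by at most $4rN$ in total. The claim now follows from Step~\ref{step:chain}.

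\begin{step}
$\Sigma/\bar\tau=2D\,I$.
\end{step}
Apply Step~\ref{step:transfer} with $T=\log(1/r)$. On this time scale, Lemma~\ref{lem:coupling} shows that $X$ coincides with the random flight with probability tending to one. The diffusive limit of the flight is $\sqrt{2D}\,W$, which identifies $\Sigma/\bar\tau$. Since the limit is the same along every subsequence, the theorem follows.
\end{proof}

\section{Examples: separated spheres and Poisson discs}\label{sec:examples}
In this section we verify \textbf{(S)} for the two families in Theorem~\ref{thm:main}(i). Put $\beta_0=1/(2d^2)$, and call two points of $\eta$ \emph{neighbours} if they are within $r^{1-\beta_0}$ of each other. Centres that are not neighbours satisfy $g\leq r^{\beta_0}$. The points with at least $d$ neighbours have intensity at most
\begin{equation}\label{eq:crowded}
\rho\,\big(C\rho\,r^{d(1-\beta_0)}\big)^d\leq Cr^{1/2}.
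\end{equation}

\begin{theorem}
If $A>1+d/2$, then \textbf{(S)} holds.
\end{theorem}
\begin{proof}
Declare a point wild if it has at least $d$ neighbours, and take $\beta=\beta_0/2$. The bound on the intensity is \eqref{eq:crowded}. Distinct points of $\omega$ satisfy $g\leq1/(2A-3)$. So for every $b\in\cS$,
$$\sum_{b'\in\cS\setminus\{b\}}g(b,b')\leq\frac{d-1}{2A-3}+r^{\beta_0/2}.$$
For small $r$ this is at most a constant $q<1$. The sum in \eqref{eq:S} is therefore at most $|\cS|q^{N-1}$.
\end{proof}

\begin{theorem}
If $d=2$, then \textbf{(S)} holds for every $A\geq0$.
\end{theorem}
\begin{proof}
Here $\beta_0=1/8$ and $\kappa=1/2$. Take $\beta=1/32$ and $x=r^\beta$. Declare a point wild if it has two neighbours, or if it has a neighbour whose distance differs from $2r$ by at most $xr$. By \eqref{eq:crowded}, wild points have intensity at most $Cr^{1/2}+C\rho^2r^2x\leq Cx$.

A word in $\cS$ splits into \emph{runs}, which alternate between a point and its unique neighbour, and \emph{long steps} between points that are not neighbours. Give each step the weight $e^xg$. We claim that the runs from a given point, including the empty run, have total weight at most $C/x$. If the two discs are disjoint, then $g\leq1/(1+2x)$ and the claim follows.

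Suppose that the discs overlap. Take the line of their centres to be horizontal. A run takes place in one of the two wedges between the discs, say the upper one. There every normal makes an angle at least $c\sqrt x$ with the horizontal, and points upwards. At each interior collision of the run, the angle between the velocity and the upward vertical therefore decreases by at least $2c\sqrt x$. So a run that is followed by a trajectory has at most $C/\sqrt x$ steps, and the claim holds again.

A long step followed by a run has total weight at most $|\cS|\,e^xr^{1/8}\,C/x\leq Cr^{1/16}\leq1/2$. Hence the words of all lengths have total weight at most $C|\cS|/x$. The sum in \eqref{eq:S} is thus at most $Cr^{-1/16}e^{-x(N-1)}$, and $x\geq r^{\kappa/2}$.
\end{proof}

In particular, Poisson discs in the plane diffuse with $D=3/8$ on all time scales up to $\exp(r^{-\gamma_0})$. In three dimensions, Lorentz's value $D=1/3$ holds on the same range once the hard core exceeds $5/4$ of the diameter of a ball, and up to $r^{-10/3+\varepsilon}$ for Poisson balls.

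\begin{remark}
For Poisson balls in $d=3$, overlapping triples have intensity of order one, so they cannot be declared wild. We have not been able to prove \eqref{eq:S} for the words that remain in such a triple. This is the only missing input for extending that model to the stretched exponential range.
\end{remark}

\end{document}
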